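\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\fix}{\operatorname{fix}}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\des}{\operatorname{des}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\av}{\overline{\Delta}}

\begin{document}

\title{A total variation rule of thumb for riffle shuffling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60B15; Secondary 60C05, 60J10}
\keywords{card shuffling, repeated cards, cutoff phenomenon, typical starting state}

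\begin{abstract}
A deck has $n$ cards of $m$ types. We prove that, from almost every initial order, $\frac12\log_2 n+\log_2 m$ riffle shuffles are necessary and sufficient to mix it in total variation. This holds for every $m$ between $2$ and $n$, whatever the number of cards of each type. The case $m=n$ is the $\frac32\log_2 n$ of Bayer and Diaconis. We also give initial orders of a red-black deck from which there is no cutoff.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns Gilbert-Shannon-Reeds shuffles of a deck in which some cards are indistinguishable. In an \emph{$a$-shuffle}, $n$ cards are cut into $a$ packets of multinomial sizes, and the packets are interleaved uniformly at random. Write $\rho(i)$ for the final position of the card that starts at position $i$. Bayer and Diaconis \cite{BD} show that $k$ ordinary shuffles make one $2^k$-shuffle, and that $\rho$ has probability
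\begin{equation}\label{eq:BD}
Q_a(\rho)=\frac1{a^n}\binom{n+a-1-\des(\rho)}{n},
\end{equation}
where $\des$ counts descents. They deduce that distinct cards mix in total variation after $\frac32\log_2n$ shuffles.

Now let the deck have $D_i\ge1$ cards of type $i$, for $1\le i\le m$, with $m\ge2$. Let $\Omega$ be the set of its arrangements, $U$ the uniform distribution on $\Omega$, and $Q_a(w,v)$ the chance that an $a$-shuffle turns $w$ into $v$. The distance to uniformity from the start $w$, and its average over starts, are
\[
\Delta_w(a)=\frac12\sum_{v\in\Omega}|Q_a(w,v)-U(v)|,\qquad
\av(a)=\frac1{|\Omega|}\sum_{w\in\Omega}\Delta_w(a).
\]

Assaf, Diaconis and Soundararajan \cite{ADS} treat a sorted deck in the separation metric. Their rule of thumb says that mixing takes about $\log_2n+\log_2m$ shuffles, with almost no dependence on the $D_i$. They also point out that the initial order can change the answer. A deck gathered up after play is rarely sorted, and total variation is the metric behind the familiar `seven shuffles'. So one wants a rule for total variation that applies to an ordinary starting order. Here it is.

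\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Consider any deck of $n$ cards of $m\ge2$ types, and put $\theta=m\sqrt n/a$. Then
\begin{enumerate}
\item $\av(a)\ge 1-C\theta^{-1/5}$ for every $a$;
\item $\av(a)\le C\theta^{1/3}$ for every $a\ge\sqrt{mn}\,(\log n)^5$.
\end{enumerate}
\end{theorem}

Since $\Delta_w(2^k)$ is nonincreasing in $k$, Markov's inequality turns this into a cutoff for individual starts.

\begin{corollary}\label{cor:main}
For each $\varepsilon>0$ there is a constant $c$ such that, for every deck, all but a fraction $\varepsilon$ of the initial orders $w$ satisfy
\begin{align*}
\Delta_w(2^k)&\ge1-\varepsilon&&\text{for } k\le\tfrac12\log_2n+\log_2m-c,\\
\Delta_w(2^k)&\le\varepsilon&&\text{for } k\ge\tfrac12\log_2n+\log_2m+c+5\log_2\log n .
\end{align*}
The term $5\log_2\log n$ may be omitted when $m\ge(\log n)^{10}$.
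\end{corollary}

The multiplicities do not enter at all. Half red and half black takes $\frac12\log_2n$ shuffles, as does a single marked card. Each doubling of the number of types costs one more shuffle, all the way up to $m=n$. Table~\ref{tab:rule} lists some values.

\begin{table}[ht]
\caption{The two rules of thumb for $n=52$.}\label{tab:rule}
\begin{tabular}{l|ccccc}
\hline
 & colors & suits & blackjack & ranks & distinct\\
$m$ & 2 & 4 & 10 & 13 & 52\\ \hline
$\frac12\log_2n+\log_2m$ & 3.9 & 4.9 & 6.2 & 6.6 & 8.6\\
$\log_2n+\log_2m$ & 6.7 & 7.7 & 9.0 & 9.4 & 11.4\\ \hline
\end{tabular}
\end{table}

\noindent\emph{Remarks on Table~\ref{tab:rule}.} The first rule is for total variation from a typical start, and the second is for separation from the sorted start. The entries are values of asymptotic formulae. Our constants are not designed to give bounds at $n=52$.

\medskip
The words `almost every' cannot be replaced by `every'. Some orders mix much more slowly, and do so without a cutoff.

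\begin{theorem}\label{thm:nocutoff}
For each $\varepsilon>0$ there are $c_1,c_2>0$ such that, whenever $n$ is a sufficiently large power of $16$, some arrangement $w$ of $n/2$ red and $n/2$ black cards satisfies
\[
1-\varepsilon\le\Delta_w(2^k)\le1-c_1\quad\text{for}\quad
\tfrac12\log_2n+6\log_2\log n\le k\le\tfrac34\log_2n-c_2 .
\]
\end{theorem}

The upper bound comes from comparing two independent $a$-shuffles $\rho,\rho'$ through the permutation
\[
\sigma=\rho^{-1}\rho'.
\]
Every irreducible character has nonnegative mean at $\sigma$, and the averaged chi-square distance is a sum of these means. Positivity lets us bound the sum using only two statistics of $\sigma$. Section~\ref{sec:fix} treats its number of fixed points, which controls the representations with a long first row. Section~\ref{sec:cyc} treats its number of cycles, which controls all the others. The main point there is that the law of $\sigma$ is invariant under permutations within the rows, and within the columns, of a certain array. Section~\ref{sec:upper} combines the two estimates, Section~\ref{sec:lower} proves the lower bound, and Section~\ref{sec:start} proves Theorem~\ref{thm:nocutoff}.

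\subsection*{Literature review}
The time $\frac32\log_2n$ for distinct cards goes back to Aldous \cite{Al} and was made precise in \cite{BD}. Repeated cards were taken up by Conger and Viswanath \cite{CV1,CV2}. They found formulae for special decks and gave Monte Carlo estimates of total variation. They also proved that computing the transition probabilities is $\#P$-complete in general, which helps explain why \eqref{eq:BD} does not settle the matter.

The closest work to ours is \cite{ADS}, together with that of Conger and Howald \cite{CH}. Besides the separation rule, \cite{ADS} gives total variation asymptotics for a single card and compares two starting patterns after one shuffle. Conger and Howald allow any start. For a fixed deck they find the coefficient of $1/a$ in $\Delta_w(a)$ as $a\to\infty$; see also \cite{BS}. That expansion is not uniform in $n$, so it does not locate a cutoff. Chapter 4 of \cite{DF} surveys the area. We know of no earlier determination of the mixing time from a typical order, even for a red-black deck. For transpositions and $k$-cycles acting on repeated cards, see Shen \cite{Sh1,Sh2}. In those chains the initial order plays no role.

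Several of our tools are borrowed. Bounding total variation by a sum over representations is the method of Diaconis and Shahshahani \cite{Di}. Truncated second moments of two independent shuffles are used for distinct cards by Sellke \cite{Se} and by Sellke, Shi and Wang \cite{SSW}. Lemma~\ref{lem:gamma} is a relative of the Poisson summation estimate in \cite{ADS}. Permuting the rows and then the columns of an array is the shuffle studied by H{\aa}stad \cite{Ha}, although we need a different fact about it. The Poisson equation is a standard route to concentration for Markov chains \cite{GO}.

\subsection*{A note on typical starts}
In $\av$ the distance is taken first and the average second. Thus the initial order is known exactly to anyone who wants to exploit the shuffle, and it contributes no randomness.

The same average also answers a question about dealing. Suppose $n$ distinct cards are shuffled and then dealt into $m$ hands of sizes $D_i$, following a fixed pattern $v\in\Omega$. The distance of the hands from uniform is $\frac12\sum_w|Q_a(w,v)-U(w)|$; see \cite{CH}. Its average over $v$ is again $\av(a)$, so Corollary~\ref{cor:main} holds for almost every dealing pattern as well.

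Throughout, $C$ and $c$ are positive absolute constants that may change from line to line, $(y)_d=y(y-1)\cdots(y-d+1)$, and
\[
\kappa=n/a,\qquad L=\log n .
\]

\section{Following $d$ cards}\label{sec:fix}

We use the geometric description of an $a$-shuffle from \cite{BD}. Drop $n$ independent uniform points in $[0,a)$ and list them as $X_1<\dots<X_n$. Let $\rho(i)$ be the rank of the fractional part $\{X_i\}$ among all the fractional parts. Then $\rho$ has law $Q_a$, and it is independent of the unordered set of fractional parts.

The $n+1$ spacings of these points are distributed as independent exponentials of rate $\kappa$, conditioned to have sum $a$. Let $g_j$ be the density of a sum of $j$ such exponentials, and put
\[
g_j^\circ(y)=\sum_{l\in\mathbb Z}g_j(y+l),\qquad \epsilon_j=\sup_y|g_j^\circ(y)-1| .
\]
Stirling's formula gives
\begin{equation}\label{eq:stirling}
\sup g_j\le \kappa/\sqrt j,\qquad g_{n+1}(a)\ge\kappa/(e\sqrt n).
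\end{equation}

\begin{lemma}\label{lem:gamma}
With norms taken on $[0,1)$,
\[
\epsilon_j\le\frac{\kappa}{\sqrt j},\qquad
\sum_{j\ge1}\bigl(\|g_j^\circ\|_2^2-1\bigr)=\frac{\kappa^2}{12},\qquad
\sum_{j\ge1}\epsilon_j\le\kappa+\frac{\kappa^2}6 .
\]
\end{lemma}

\begin{proof}
The sum of a unimodal density over a translate of $\mathbb Z$ differs from its integral by at most its supremum. This gives the first claim. The $l$th Fourier coefficient of $g_j^\circ$ has modulus $\phi_l^j$, where $\phi_l^2=\kappa^2/(\kappa^2+4\pi^2l^2)$, and $\sum_{l\ne0}\phi_l^2/(1-\phi_l^2)=\kappa^2/12$. Parseval's identity gives the second claim. For the third, use $\epsilon_j\le\sum_{l\neq0}\phi_l^j$ when $j\ge2$, and $1/(1-\phi_l)\le2/(1-\phi_l^2)$.
\end{proof}

For $I=\{i_1<\dots<i_d\}$, let $F_I$ be the density of $(\{X_{i_1}\},\dots,\{X_{i_d}\})$ on $[0,1)^d$. With $a$ and $d$ fixed, put $W(n)=\binom nd^{-1}\sum_I\|F_I\|_2^2$.

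\begin{lemma}\label{lem:W}
If $1\le d\le\min\{n,\,a/(12\sqrt n)\}$, then $W(n)\le C$.
\end{lemma}

\begin{proof}
Set $i_0=0$, $i_{d+1}=n+1$ and $j_s=i_{s+1}-i_s$ for $0\le s\le d$. For $t\in[0,1)^d$ set $t_0=t_{d+1}=0$ and $y_s=t_{s+1}-t_s$. The description of the spacings gives
\[
F_I(t)=\frac{\P(Z_0+\dots+Z_d=a)}{g_{n+1}(a)}\prod_{s=0}^dg^\circ_{j_s}(y_s),
\]
where the $Z_s$ are independent and $Z_s$ has probabilities proportional to $g_{j_s}$ on $y_s+\mathbb Z$. Each $Z_s$ is log-concave, and so is their sum. By \cite[Theorem 1.1]{BMM}, the largest atom of a log-concave lattice variable $Z$ lies between $(1+12\Var Z)^{-1/2}$ and $2(1+4\Var Z)^{-1/2}$.

Call $s$ long if $j_s\ge36\kappa^2$. The remaining $j_s$ add up to at most $36(d+1)\kappa^2\le n/2$, so the long ones add up to at least $n/2$. If $s$ is long, then $5/6\le g^\circ_{j_s}\le7/6$, and the atoms of $Z_s$ are at most $6\kappa/(5\sqrt{j_s})\le1/5$. Hence $\Var Z_s\ge cj_s/\kappa^2$. The sum therefore has variance at least $cn/\kappa^2$ and atoms at most $C\kappa/\sqrt n$. By \eqref{eq:stirling}, $F_I(t)\le C\prod_sg^\circ_{j_s}(y_s)$.

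Bound one long factor by $7/6$ and integrate over the other $d$ increments. This yields
\[
\|F_I\|_2^2\le C\sum_{S\subsetneq\{0,\dots,d\}}\ \prod_{s\in S}\bigl(\|g^\circ_{j_s}\|_2^2-1\bigr).
\]
For such an $S$, the proportion of sets $I$ with prescribed values $(j_s)_{s\in S}$ is at most $\binom{n-|S|}{d-|S|}/\binom nd\le(d/n)^{|S|}$. By Lemma~\ref{lem:gamma},
\[
W(n)\le C\Bigl(1+\frac{d\kappa^2}{12n}\Bigr)^{d+1}\le C\exp\Bigl(\frac{d(d+1)n}{12a^2}\Bigr)\le C.\qedhere
\]
\end{proof}

Next we pass from fractional parts to positions in the deck. Let $\fix\sigma$ be the number of fixed points of $\sigma$.

\begin{proposition}\label{prop:fix}
If $1\le d\le\min\{n,\,a/(12\sqrt n)\}$, then $\E(\fix\sigma)_d\le C$.
\end{proposition}

\begin{proof}
Take $n$ independent uniform numbers $t_j\in[0,1)$. Give each of them two independent uniform integer parts in $\{0,\dots,a-1\}$, producing a left point and a right point in $[0,a)$. The left points define $\rho$ and the right points define $\rho'$. These shuffles are independent, since each depends only on its own integer parts listed in the order of the $t_j$. The fixed points of $\sigma$ correspond to those $j$ whose left and right points have equal rank.

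Mark $j=1,\dots,d$. Then $\E(\fix\sigma)_d=(n)_d\,d!\,\P(A)$, where $A$ is the following event: the marked points are in increasing order on both sides, and for each $0\le s\le d$ the $s$th gap between them contains the same number of unmarked points on both sides.

Condition on the marked points, and let $\ell_s,\ell'_s$ be the lengths of the gaps on the two sides. As $t$ varies, the number of points of $t+\mathbb Z$ in a given interval takes at most two consecutive values, and its mean is the length of the interval. Two such counts have covariance at most $1/4$. So an unmarked $j$ falls in left gap $s$ and right gap $s'$ with probability at most
\[
\frac{\ell_s}{a}\cdot\frac{\ell'_{s'}}{a}+\frac{\omega}{(d+1)^2},\qquad \omega=\frac{(d+1)^2}{4a^2}\le\frac1n.
\]
Both terms are product measures in $(s,s')$.

For $k=(k_0,\dots,k_d)$ with sum $n'-d$, and $t\in[0,1)^d$, define $f_k(t)$ as follows. Place $d$ marked points with fractional parts $t$ and uniform integer parts, and then $n'-d$ further uniform points. Let $f_k(t)$ be the chance that the marked points are in increasing order and the gap counts are $k$. Then $(n')_df_k$ is one of the densities $F_I$ for a deck of $n'$ cards. Hence
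\[
\sum_{|k|=n'-d}\|f_k\|_2^2=\frac{W(n')}{d!\,(n')_d}.
\]
Now expand according to the number $r$ of unmarked points for which the second product measure is used. Let $V_r$ be a multinomial vector with $r$ trials and $d+1$ equally likely outcomes, and let $f_k=0$ if $k$ has a negative entry. By Jensen's inequality,
\[
\P(A)\le\sum_{r=0}^{n-d}\binom{n-d}r\omega^r\sum_{|k|=n-d}\|\E f_{k-V_r}\|_2^2
\le\sum_{r=0}^{n-d}\binom{n-d}r\omega^r\frac{W(n-r)}{d!\,(n-r)_d}.
\]
Since $\binom{n-d}r(n)_d/(n-r)_d=\binom nr$, Lemma~\ref{lem:W} gives $\E(\fix\sigma)_d\le C(1+\omega)^n\le C$.
\end{proof}

\section{Counting cycles}\label{sec:cyc}

Let $\cyc$ denote the number of cycles. For a uniform permutation, the mean of $q^{\cyc}$ is $\binom{n+q-1}{q-1}$. We show that $\sigma$ matches this up to a factor $C^q$. In this section $\rho$ and $\rho'$ are built from independent point sets $X$ and $X'$.

\begin{proposition}\label{prop:cyc}
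Let $n$ be sufficiently large, let $2\le q\le n$ be an integer, and suppose $3a\ge\max\{q\sqrt n,\sqrt{qn}\,L^5\}$. There is an event $\cG$ determined by $X$, with $\P(\cG)\ge1-1/n$, such that
\[
\E\bigl[q^{\cyc\sigma};\,\cG\cap\cG'\bigr]\le(Cn/q)^{q-1}.
\]
Here $\cG'$ is the same event for $X'$.
\end{proposition}

The proof rests on an inequality that has nothing to do with riffle shuffles. Its useful feature is that $\tau$ is arbitrary.

\begin{lemma}\label{lem:array}
Let the elements of a finite set $H$ be placed in the boxes of a $T\times T$ array, with $n_{rt}$ of them in box $(r,t)$ and $h_t$ in column $t$. Put
\[
\beta_t=\max_r\frac{n_{rt}}{n_{rt}+n_{r,t+1}+\dots+n_{rT}},
\]
with $0/0=0$. Let $u$ and $u'$ be independent and uniform among the permutations of $H$ that preserve each row, and each column, respectively. For every permutation $\tau$ of $H$ and every integer $q\ge2$,
\[
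\E\,q^{\cyc(\tau u'u)}\le\prod_{t=1}^T\min\Bigl\{(1-\beta_t)^{1-q},\ \binom{h_t+q-1}{q-1}\Bigr\}.
\]
\end{lemma}

\begin{proof}
Take three copies of $H$ and draw the arcs
\[
H_1\xrightarrow{\ u\ }H_2\xrightarrow{\ u'\ }H_3\xrightarrow{\ \tau\ }H_1 .
\]
We must count the cycles of this graph. Start with the arcs of $\tau$. At stage $t=1,\dots,T$, reveal first $u^{-1}$ and then $u'$ on column $t$.

Just before stage $t$, there are $h_t$ maximal paths that begin in column $t$ of $H_3$. They end at distinct vertices of $H_1$ whose images under $u$ are still hidden. Row $r$ has $n_{rt}+\dots+n_{rT}$ such vertices, and $u$ sends a uniformly chosen set of $n_{rt}$ of them into column $t$, independently for different rows. So any $j$ given paths all continue into column $t$ of $H_2$ with probability at most $\beta_t^j$. If $b$ of the $h_t$ paths do so, then $\E\binom bj\le\binom{h_t}j\beta_t^j$, conditionally on the earlier stages.

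The cycles completed at stage $t$ are formed from these $b$ paths by $u'$, which is uniform on the column. Let $Y$ be their number. Write $q^Y$ as the sum, over all sets of completed cycles, of $q-1$ raised to the size of the set. The sum of $(q-1)^{\cyc}$ over permutations of $j$ objects is $j!\binom{q+j-2}j$. So, given the earlier stages,
\[
\E\,q^Y=\sum_{j=0}^{h_t}\E\binom bj\,\frac{j!}{(h_t)_j}\binom{q+j-2}{j}
\le\sum_{j=0}^{h_t}\binom{q+j-2}j\beta_t^j .
\]
The last sum is at most each of the two quantities in the minimum. These bounds are deterministic, so they multiply over the stages.
\end{proof}

We now find such an array inside the pair of shuffles. Until the last paragraph of this section, assume the hypotheses of Proposition~\ref{prop:cyc} and also $q\le n^{3/4}$. Set
\[
T=\Bigl\lfloor\sqrt{n/(qL^5)}\Bigr\rfloor,\quad h=\frac nT,\quad \nu=\frac n{T^2},\quad\delta=\frac\kappa T,\quad\eta=\frac1{100L}.
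\]
For large $n$,
\begin{equation}\label{eq:param}
\nu\ge qL^5,\qquad h=T\nu,\qquad\delta\le L^{-2}.
\end{equation}

Let $z_i=\lfloor TX_i\rfloor$. The \emph{row} of card $i$ is $z_i$ modulo $T$. A maximal set of cards with the same $z_i$ is a \emph{run}. Given $z$, the shuffle $\rho$ maps the cards of row $r$ onto a known interval $I_r$ of positions. This map is uniform among the bijections that are increasing on each run, and different rows are independent. Equivalently, one takes a uniform bijection and sorts it within runs.

Call a spacing \emph{short} if it is less than $1/T$. Any $j\le n$ spacings have joint density at most $\kappa^j$, so
\begin{equation}\label{eq:short}
\P(j\text{ given spacings are all short})\le\delta^j .
\end{equation}
Let $\cG$ be the event that no run has more than $L$ cards. By \eqref{eq:short}, $\P(\cG^c)\le n\delta^{\lfloor L\rfloor}\le1/n$.

Use $X'$ in the same way to define $z'$, the \emph{column} of each card, and intervals $I'_t$. A card is \emph{free} if it is alone in its run for both $X$ and $X'$. Let $N_{rt}$ be the number of cards in box $(r,t)$, let $N^*_{rt}$ be the number of these that are not free, and put $K=\max N_{rt}/\nu\ge1$. Define two events, with $\cE_2\subset\cE_1$.
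\begin{itemize}
\item[$\cE_1$:] Every row and every column has between $h/2$ and $2h$ cards, and every row has at most $\eta h$ cards that are not free.
\item[$\cE_2$:] Every box has $|N_{rt}-\nu|\le\eta\nu$ and $N^*_{rt}\le\eta\nu$.
\end{itemize}

\begin{lemma}\label{lem:cond}
Let $Z=\E[q^{\cyc\sigma}\mid z,z']$. On $\cG\cap\cG'$,
\begin{enumerate}
\item[(a)] $Z\le\exp(CqTL^2)$ always;
\item[(b)] $Z\le\exp(CqKL^2)$ on $\cE_1$;
\item[(c)] $Z\le(Cn/q)^{q-1}$ on $\cE_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
All probabilities here are conditional on $z,z'$. For (a), fix $\rho'$ and reveal $\rho^{-1}(1),\rho^{-1}(2),\dots$ in turn. Each step adds one arc of $\sigma$, and at most one choice closes a cycle. When $j$ positions remain in the current interval $I_r$, each choice has probability at most $L/j$. So $Z\le\prod_{j\le n}(1+qL/j)^T$, which gives (a).

Now assume $\cE_1$, and let $H$ be the set of free cards. Let $u,u'$ be as in Lemma~\ref{lem:array}, independent of everything else and extended by the identity outside $H$. The pair $(\rho u,\rho'u')$ has the same law as $(\rho,\rho')$. Hence $u^{-1}\sigma u'$ has the same law as $\sigma$. This change does not affect the cycles that avoid $H$; let $Y$ be their number. It replaces the first-return permutation $\sigma_H$ on $H$ by $u^{-1}\sigma_Hu'$, which is conjugate to $\sigma_Hu'u^{-1}$. Therefore
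\begin{equation}\label{eq:split}
Z\le\Pi\cdot\E\,q^Y,
\end{equation}
where $\Pi$ is the product in Lemma~\ref{lem:array}, for any ordering of the columns that we like.

We first bound $\E\,q^Y$. Say that row $r$ and column $t$ \emph{meet} if $I_r\cap I'_t\neq\emptyset$. On $\cE_1$, each row meets at most six columns and each column meets at most six rows. For cards $i,i'\notin H$, let $B(i,i')=2eL/h$ if the column of $i$ meets the row of $i'$, and let $B(i,i')=0$ otherwise. The chance that $\rho$ sends $j$ given cards of row $r$ to $j$ given positions is at most $L^j/(|I_r|)_j\le(2eL/h)^j$. Since $\sigma(i)=i'$ means $\rho(i')=\rho'(i)$, the chance that $\sigma$ contains a given family of disjoint cycles outside $H$ is at most the product of $B$ along their arcs. Expand $q^Y$ over sets of cycles as before, and then drop the requirement of disjointness. This gives
\[
\E\,q^Y\le\exp\Bigl((q-1)\sum_{l\ge1}\frac{\tr B^l}{l}\Bigr).
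\]
To bound $\tr B^l$, build a closed walk $i_1,\dots,i_l$ by first choosing the row of $i_1$, in $T$ ways. Each of $i_1,\dots,i_{l-1}$ then has at most $6\eta h$ choices, and $6\eta h\cdot2eL/h<1/2$. The last card $i_l$ lies in one of at most $36$ boxes. So $\tr B^l\le C2^{-l}L\max N^*_{rt}/\nu$, and
\begin{equation}\label{eq:Y}
\E\,q^Y\le\exp\bigl(CqL\max N^*_{rt}/\nu\bigr).
\end{equation}
This is at most $\exp(CqKL)$ on $\cE_1$ and at most $C^q$ on $\cE_2$.

For (b), note that each row has at least $h/4$ free cards and each box has at most $K\nu$. Order the columns at random. Chernoff's bound holds for sampling without replacement \cite{Ho}. It shows that a given row has fewer than $j\nu/8$ free cards in the last $j$ columns with probability at most $e^{-j/(32K)}$. By a union bound, there is an ordering for which this happens for no row and no $j\ge100KL$. For these $j$, the $j$th column from the end has $\beta_t\le8K/j\le1/2$, so it contributes at most $e^{16qK/j}$ to $\Pi$. Each of the remaining columns, at most $100KL$ in number, contributes at most $(n+1)^q$. Thus $\Pi\le\exp(CqKL^2)$.

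For (c), every box has between $(1-2\eta)\nu$ and $(1+\eta)\nu$ free cards. If $j\ge1$ columns follow column $t$, then
\[
\frac1{1-\beta_t}\le1+\frac{1+\eta}{j(1-2\eta)}\le\Bigl(1+\frac1j\Bigr)^{1+4\eta}.
\]
The product of these over $1\le j<T$ is $T^{1+4\eta}\le2T$. The last column contributes at most $(Ch/q)^{q-1}$. So $\Pi\le(Cn/q)^{q-1}$. In both cases, \eqref{eq:split} and \eqref{eq:Y} finish the proof.
\end{proof}

\begin{lemma}\label{lem:tails}
We have $\P(\cE_1^c)\le Cne^{-ch/L}$ and $\P(\cE_2^c)\le Cne^{-c\nu/L^2}$. For $y\ge2$, $\P(K\ge y)\le Cne^{-cy\nu}$.
\end{lemma}

\begin{proof}
Row and column sizes are binomial with mean $h$, so each leaves $[h/2,2h]$ with probability at most $2e^{-ch}$. Consider a row with at most $2h$ cards. Its points fall independently into $a$ intervals of length $1/T$. Placed one at a time, each lands in an occupied interval with probability at most $2h/a=2\delta$. Also, at most $4h$ spacings of $X'$ are adjacent to the cards of this row. If more than $\eta h$ of these cards are not free, there must be at least $j=\lceil\eta h/4\rceil$ such collisions, or at least $j$ short spacings among those adjacent ones. Using \eqref{eq:short} for the latter, each alternative has probability at most $(4h\delta)^j/j!\le e^{-j}$. This proves the first bound.

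For the other two, fix a box and count separately the cards in the top and bottom halves of the deck. The reflection $x\mapsto a-x$ lets us consider only the top $k\le\lceil n/2\rceil$ cards. By \eqref{eq:stirling}, the first $k+1$ spacings of $X$ have density at most $C$ times that of independent exponentials, and the same holds for $X'$. At the cost of a constant factor in probability, we may take all these spacings to be independent.

Let $\Xi_i$ consist of $\{X_i\}$, $\{X'_i\}$ and the four spacings adjacent to $X_i$ and $X'_i$. This is a Markov chain, with kernel $P$ say. Let $V(\Xi_i)$ be the indicator that card $i$ is in the box, and put $\bar V=T^{-2}$. Alternatively, let it be the indicator that card $i$ is in the box and one of the four spacings is short, and put $\bar V=T^{-2}(1-e^{-4\delta})$. The second choice gives an upper bound for $N^*_{rt}$.

For $j\ge3$, each fractional part in $\Xi_{i+j}$ contains $j-2$ summands that are independent of $\Xi_i$ and of the four spacings in $\Xi_{i+j}$. So for either choice of $V$,
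\[
|P^jV-\bar V|\le T^{-2}(2\epsilon_{j-2}+\epsilon_{j-2}^2).
\]
We use Lemma~\ref{lem:gamma}, with $\epsilon_j^2\le\kappa^2/j$ for $j\le n$ and $\epsilon_j\le1$ for $j>n$. It shows that these bounds add up to at most $CT^{-2}(\kappa+\kappa^2L)\le C(\delta+\delta^2L)\le1$. Thus $G=\sum_{j\ge0}(P^jV-\bar V)$ satisfies $|G|\le4$ and $G-PG=V-\bar V$.

For $|s|\le1/16$, put $\psi=1+sG\in[3/4,5/4]$. Since $|s/\psi-s|\le8s^2$,
\[
P\psi=\psi-s(V-\bar V)\le\psi\exp\bigl(-(s-8s^2)V+(s+8s^2)\bar V\bigr).
\]
Iterating, we see that $\Sigma=\sum_{i\le k}V(\Xi_i)$ satisfies $\E e^{(s-8s^2)\Sigma}\le2e^{(s+8s^2)k\bar V}$. As $k\bar V\le\nu$, Markov's inequality gives
\[
\P(|\Sigma-k\bar V|\ge x)\le4\exp\bigl(-c\min\{x,x^2/\nu\}\bigr).
\]
Take $x=\eta\nu/4$ for $\cE_2$, noting that $4\delta\le\eta/2$, and take $x=y\nu/4$ for $K$. A union bound over the boxes completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cyc}]
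If $q\le n^{3/4}$, Lemma~\ref{lem:cond} bounds the expectation by
\[
(Cn/q)^{q-1}+e^{CqL^2}\P(\cE_2^c)+\sum_{y=2}^\infty e^{CqyL^2}\P(K\ge y)+e^{CqTL^2}\P(\cE_1^c).
\]
By Lemma~\ref{lem:tails} and \eqref{eq:param}, the last three terms add up to less than $1$ for large $n$.

If $q>n^{3/4}$, let $\cG$ be the whole space. By \eqref{eq:BD} and $3a\ge q\sqrt n$, we have $n!\,Q_a\le e^{n^2/(2a)}\le e^{2q}$. If $\rho$ were uniform then $\sigma$ would be uniform, so $\E\,q^{\cyc\sigma}\le e^{2q}\binom{n+q-1}{q-1}\le(Cn/q)^{q-1}$.
\end{proof}

\section{Approach to uniformity for general decks}\label{sec:upper}

For a partition $\lambda$ of $n$, write $r=n-\lambda_1$ and let $\mu=(\lambda_2,\lambda_3,\dots)$, a partition of $r$. Let $f^\mu$ count the standard tableaux of shape $\mu$, and let $s_\lambda(1^q)$ count the semistandard tableaux of shape $\lambda$ with entries at most $q$.

We need the multiplicity of the irreducible character $\chi_\lambda$ in three permutation representations. All three follow from Young's rule \cite{Di,Mac}.
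\begin{itemize}
\item On $\Omega$, it is the Kostka number $K_{\lambda D}$. This vanishes if $\lambda$ has more than $m$ rows.
\item On ordered $d$-tuples of distinct positions, the character is $(\fix)_d$. The multiplicity is $\binom drf^\mu$ when $r\le d\le n/2$.
\item On all words in $q$ letters, the character is $q^{\cyc}$ and the multiplicity is $s_\lambda(1^q)$.
\end{itemize}
A tableau of content $D$ is determined by its rows below the first, and these contain no $1$. A semistandard tableau is determined by its standardization and its multiset of entries. Hence
\begin{equation}\label{eq:kostka}
K_{\lambda D}\le s_\mu(1^{m-1})\le\binom{m+r-2}rf^\mu .
\end{equation}
This is where the dependence on the $D_i$ disappears.

The next lemma shows that tripling the number of letters gives much more weight to shapes with large $r$. That is why the loss of $C^q$ in Proposition~\ref{prop:cyc} is harmless.

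\begin{lemma}\label{lem:weyl}
If $\lambda$ has at most $m$ rows and $r\ge m/2$, then
\[
s_\lambda(1^{3m})\ge C^{-m}\Bigl(\frac nm\Bigr)^{3m-1}\Bigl(\frac rm\Bigr)^{m+1}s_\mu(1^{m-1}).
\]
\end{lemma}

\begin{proof}
Put $q=3m$. Weyl's formula reads
\[
s_\lambda(1^q)=\prod_{1\le i<j\le q}\Bigl(1+\frac{\lambda_i-\lambda_j}{j-i}\Bigr).
\]
The pairs with $2\le i<j\le m$ contribute $s_\mu(1^{m-1})$.

Each pair with $i=1$ and $j\le m$ contributes at least $n/(4r)$. This is clear if $r\ge n/4$. Otherwise $\lambda_1-\lambda_j\ge n/2$, and the factor is at least $n/(2m)\ge n/(4r)$.

The pairs with $i\le m<j$ contribute at least $\prod_i(1+\lambda_i/q)^{2m}$. The rows can be split into two groups whose total lengths have product at least $nr/8$. Indeed, if $\lambda_1\ge n/4$, put the first row in a group by itself. If not, both groups can be given total length at least $n/4$. So $\prod_i(1+\lambda_i/q)\ge nr/(8q^2)$.

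All other factors equal $1$. The lemma follows on multiplying $(n/(4r))^{m-1}$ by $(nr/(8q^2))^{2m}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
We may assume that $\theta$ is less than a small absolute constant. First suppose $m/n\ge\theta^{2/3}$. By \eqref{eq:BD},
\[
n!\,Q_a(\rho)\le\exp\Bigl(\kappa\Bigl(\frac{n-1}2-\des\rho\Bigr)\Bigr).
\]
For uniform $\rho$, the number of descents is a function of $n$ independent uniform variables, each of which changes it by at most $1$. The bounded differences estimate gives $n!\sum_\rho Q_a(\rho)^2\le\exp(n^3/(2a^2))$. So $\Delta_w(a)\le Cn^{3/2}/a=C\theta n/m\le C\theta^{1/3}$ for every $w$.

Now suppose $m/n<\theta^{2/3}$. In particular, $n$ is large. Put $q=3m$ and $d=\lfloor\min\{a/(12\sqrt n),n/2\}\rfloor$. Then Propositions~\ref{prop:fix} and~\ref{prop:cyc} both apply, and $m/d\le C\theta^{2/3}$ is small.

Let $\widetilde Q$ be the law of $\rho$ restricted to $\cG$, a measure of mass $\P(\cG)$. Define
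\[
c_\lambda=\E[\chi_\lambda(\sigma);\,\cG\cap\cG'].
\]
This is the squared Hilbert-Schmidt norm of the Fourier transform of $\widetilde Q$ at $\lambda$. So $c_\lambda\ge0$, and $c_{(n)}=\P(\cG)^2$. Two shuffles take $w$ to the same arrangement exactly when $\sigma$ fixes $w$. Hence $\sum_{w,v}\widetilde Q(w,v)^2=\sum_\lambda K_{\lambda D}c_\lambda$, and the Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:ubl}
\av(a)\le\frac1n+\frac12\Bigl(\sum_{\lambda\ne(n)}K_{\lambda D}\,c_\lambda\Bigr)^{1/2}.
\end{equation}

For $1\le r\le d/4$, using $m\le d/2$, we have
\[
\binom{m+r-2}r\Big/\binom dr=\prod_{j=0}^{r-1}\frac{m-1+j}{d-j}\le\frac md .
\]
By \eqref{eq:kostka} and positivity, these shapes contribute at most $(m/d)\,\E(\fix\sigma)_d\le Cm/d$ to the sum in \eqref{eq:ubl}. By \eqref{eq:kostka}, Lemma~\ref{lem:weyl} and positivity, the shapes with $r>d/4$ contribute at most
\[
C^m\Bigl(\frac mn\Bigr)^{q-1}\Bigl(\frac{4m}d\Bigr)^{m+1}\E\bigl[q^{\cyc\sigma};\cG\cap\cG'\bigr]
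\le\Bigl(\frac{Cm}d\Bigr)^{m+1}\le\frac{Cm}d .
\]
Thus $\av(a)\le1/n+C\sqrt{m/d}\le C\theta^{1/3}$.
\end{proof}

\section{Detecting too few shuffles}\label{sec:lower}

It is convenient to relabel. Take $n$ cards $p$ with their types fixed, and give each an independent uniform point $x_p\in[0,a)$. Let $w$ list the types in increasing order of $x_p$. Let $v$ list them in increasing order of further numbers $y_p\in[0,1)$. We compare two laws. Under $\P$, we take $y_p=\{x_p\}$. Under $\P_0$, the $y_p$ are uniform and independent of each other and of the $x_p$.

Under both laws $w$ is uniform. Given $w$, the word $v$ is an $a$-shuffle of $w$ under $\P$, and it is uniform under $\P_0$. Also, under both laws, the unordered set of the $y_p$ is a uniform sample independent of $(w,v)$. It follows that
\begin{equation}\label{eq:test}
\av(a)\ge\P(A)-\P_0(A)
\end{equation}
for any event $A$ determined by $w$ and by the set of $y$-values of each type. We use one test when there are few types and another when there are many.

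\begin{lemma}\label{lem:few}
For every deck, $1-\av(a)\le C(a^2/n)^{1/5}$.
\end{lemma}

\begin{proof}
Choose real weights $\omega_p$, constant on each type, with $\sum\omega_p=0$ and $\sum\omega_p^2=1$. Let $r_p$ be the rank of $x_p$, and put
\[
\xi=\sum_p\omega_p\cos(2\pi y_p),\qquad\xi'=\sum_p\omega_p\cos\frac{2\pi ar_p}{n+1}.
\]
Then $\xi'$ is a function of $w$. The ranks form a uniform permutation, independent of the order statistics $X_i$. So under $\P$,
\[
\E(\xi-\xi')^2\le\frac{4\pi^2}{n-1}\sum_i\Var X_i\le\frac{Ca^2}n .
\]

Under $\P_0$, the variable $\xi$ is independent of $\xi'$, and its characteristic function is $\varphi(t)=\prod_pJ_0(\omega_pt)$. The Bessel function satisfies $|J_0(t)|\le(1+ct^2)^{-1/4}$, and therefore $\varphi$ satisfies the same bound. Esseen's inequality \cite{Es} says that an interval of length $2\varepsilon$ has probability at most $C\varepsilon\int_{|t|\le1/\varepsilon}|\varphi(t)|\,dt$. This is at most $C\sqrt\varepsilon$. Apply \eqref{eq:test} to $A=\{|\xi-\xi'|\le\varepsilon\}$ with $\varepsilon=(a^2/n)^{2/5}$.
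\end{proof}

\begin{lemma}\label{lem:many}
If $m\ge8$ and $\theta\ge1$, then $1-\av(a)\le C(\theta^{-1/4}+1/m)$.
\end{lemma}

\begin{proof}
Let $M=\lfloor m/8\rfloor$, and set aside the $4M$ types with the fewest cards. The other cards number $N\ge n/2$. We use them as a ruler: their points cut $[0,a)$ into gaps numbered $0,\dots,N$. Let $r(x)$ be the number of the gap containing $x$. In this proof $e(x)=e^{2\pi ix}$, and integrals and norms refer to the uniform probability measure on $[0,a)$.

Group the $4M$ types into $2M$ pairs. On the cards of each pair $\alpha$, choose real weights $\omega_p$, constant on each of the two types, with sum $0$ and sum of squares $1$. Put $\xi_\alpha=\sum_{p\in\alpha}\omega_pe(y_p)$. Divide the pairs into two families $\mathcal A,\mathcal B$ of size $M$, and define
\[
S=\sum_{\alpha\in\mathcal A,\ \beta\in\mathcal B}\xi_\alpha\overline{\xi_\beta}
\sum_{p\in\alpha,\ p'\in\beta}\omega_p\omega_{p'}\Phi(x_p,x_{p'}).
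\]
The kernel $\Phi(x,x')$ will depend only on $r(x)$, $r(x')$ and the sign of $x-x'$. The inner sum is then a function of $w$, so \eqref{eq:test} applies to events defined by $S$.

Condition on the ruler. The random linear functionals $G_\alpha(f)=\xi_\alpha\sum_{p\in\alpha}\omega_pf(x_p)$ are independent. The mean of $G_\alpha(f)$ is $\int fe$ under $\P$, and $0$ under $\P_0$. Under either law $\E|G_\alpha(f)|^2\le3\|f\|_2^2$. To see this, subtract from $f$ its mean, which does not change $G_\alpha(f)$, and expand the square; only terms whose indices pair off survive. The same holds with $\xi_\alpha$ and $e$ conjugated.

Now $S$ is the tensor product of two independent sums of $M$ such functionals, applied to $\Phi$. Put
\[
\gamma=\iint\Phi(x,x')e(x-x'),\quad
\Phi_1(x)=\int\Phi(x,x')e(-x')\,dx',\quad
\Phi_2(x')=\int\Phi(x,x')e(x)\,dx .
\]
Splitting each sum into its mean and its fluctuation shows that $S$ has conditional mean $M^2\gamma$ under $\P$ and $0$ under $\P_0$. In both cases its conditional variance is at most
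\[
9M^2\|\Phi\|_2^2+3M^3\bigl(\|\Phi_1\|_2^2+\|\Phi_2\|_2^2\bigr).
\]
For our kernels $\gamma$ will be real. Taking $A=\{\operatorname{Re}S\ge M^2\gamma_0/2\}$ for a constant $\gamma_0>0$, Chebyshev's inequality gives
\begin{equation}\label{eq:cheb}
1-\av(a)\le\P(\gamma<\gamma_0)+\frac C{\gamma_0^2}\,
\E\Bigl[\frac{\|\Phi\|_2^2}{M^2}+\frac{\|\Phi_1\|_2^2+\|\Phi_2\|_2^2}M\Bigr].
\end{equation}

\emph{Case 1: $m^2\le\theta^{3/2}n/2$.} Put $B=\lceil m^2\theta^{-3/2}\rceil\le N$. Group the gaps into $B$ blocks of consecutive gaps, as evenly as possible. Let $\psi(x)=e(a\,r(x)/(N+1))$. Set $\Phi(x,x')=\overline{\psi(x)}\psi(x')$ if $x,x'$ lie in the same block, and $\Phi=0$ otherwise. The measure $\ell_b$ of block $b$ is a beta variable with $\E\ell_b^2\le C/B^2$ and $\E\ell_b^3\le C/B^3$. Hence
\[
\E\|\Phi\|_2^2=\sum_b\E\ell_b^2\le\frac CB,\qquad
\E\|\Phi_j\|_2^2\le\sum_b\E\ell_b^3\le\frac C{B^2}\quad(j=1,2).
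\]
Moreover,
\[
\gamma=\sum_b\Bigl|\int_b\overline\psi e\Bigr|^2\ge\frac{R^2}B,\qquad\text{where } R=\sum_b\Bigl|\int_b\overline\psi e\Bigr|\le1 .
\]
The length of $j$ consecutive gaps has mean $aj/(N+1)$ and standard deviation at most $a\sqrt j/N$. So the largest difference between $\overline\psi e$ on a given gap and its value at the left end of the block has root mean square at most $Ca/\sqrt{nB}$. The measure of a gap has root mean square at most $C/N$. Summing over the gaps with the Cauchy-Schwarz inequality gives
\[
\E(1-R)\le Ca/\sqrt{nB}\le C\theta^{-1/4}.
\]
With $\gamma_0=1/(4B)$, the right side of \eqref{eq:cheb} is at most $C(\theta^{-1/4}+B/M^2+1/M)\le C(\theta^{-1/4}+1/m)$.

\emph{Case 2: $m^2>\theta^{3/2}n/2$.} Now $\kappa^2=\theta^2n/m^2<2\theta^{1/2}$, and $m>\theta^{3/2}/2$ because $n\ge m$. Set $\Phi(x,x')=-i\operatorname{sgn}(x-x')$ if $x,x'$ lie in the same gap, and $\Phi=0$ otherwise. Then $\E\|\Phi\|_2^2\le C/n$. Since $e$ has period $1$ and mean zero, $|\Phi_1|,|\Phi_2|\le C/a$. If gap $j$ has length $u_j/(2\pi)$, direct integration gives
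\[
\gamma=\frac1{2\pi^2a^2}\sum_j(u_j-\sin u_j).
\]
The $u_j$ add up to $2\pi a$, and those with $u_j\ge1/\kappa$ account for at least half of this. Since $u-\sin u\ge cu\min\{1,u^2\}$, we always have $\gamma\ge\gamma_0:=c/(a\theta^{1/2})$. The right side of \eqref{eq:cheb} is then at most $C(1/\theta+\theta/m)\le C\theta^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
We may assume $\theta\ge64$. If $m\le\theta^{1/2}$, then $a^2/n=m^2/\theta^2\le1/\theta$, and Lemma~\ref{lem:few} applies. Otherwise use Lemma~\ref{lem:many}.
\end{proof}

\section{A starting pattern without cutoff}\label{sec:start}

The idea is to put a striped block of about $\sqrt n$ cards on top of a typical deck. The stripes survive for $\frac34\log_2n$ shuffles. The block is too short, however, to make the shuffled deck recognizable with near certainty.

\begin{proof}[Proof of Theorem~\ref{thm:nocutoff}]
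Fix a large power of two $A$, and put $\ell=A\sqrt n$ and $p=An^{1/4}/2$. Let the top $\ell$ cards of $w$ be $p$ reds, then $p$ blacks, and so on. This block has equally many cards of each color. Arrange the remaining cards uniformly at random. Write $w_i=1$ for red and $w_i=-1$ for black. By monotonicity in $k$, it is enough to examine the two ends of the time interval.

First take $a=n/(2p)=n^{3/4}/A$, and consider
\[
\xi=n^{-1/2}\sum_iw_i\sin(2\pi X_i).
\]
As in Section~\ref{sec:lower}, this can be computed from the shuffled deck and an independent uniform sample. For a uniform deck the same statistic has mean $0$ and variance $1/2$. For our deck, the terms with $i>\ell$ have mean $0$, and their sum has second moment at most $2$. For $i\le\ell$ we have $\E|X_i-i/(2p)|\le Ca\sqrt\ell/n=CA^{-1/2}$, while
\[
\sum_{i\le\ell}w_i\sin(\pi i/p)=\sum_{i\le\ell}|\sin(\pi i/p)|\ge\ell/2 .
\]
So $\xi\ge A/4$ with probability at least $1-CA^{-1/2}$. Therefore $\E\Delta_w(a)\ge1-CA^{-1/2}$. Choose $A$ so large that at least half of the choices of $w$ have $\Delta_w(a)\ge1-\varepsilon$.

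Next let $a$ be the least power of two that is at least $\sqrt nL^6$, and put $b=2\ell a/n$. For large $n$ this is an integer less than $a/2$. The number $\ell'$ of cards in the first $b$ packets is binomial with mean $2\ell$, so $\ell\le\ell'\le3\ell$ with probability $1-o(1)$. Given $\ell'$, three independent things happen. The top $\ell'$ cards receive a $b$-shuffle, the others receive an $(a-b)$-shuffle, and the top cards are placed on a uniformly chosen set $S$ of $\ell'$ positions.

Given $\ell'\in[\ell,3\ell]$ and the top $\ell'$ colors, the other cards start in uniformly random order. By Theorem~\ref{thm:main}(2), their shuffled order is within $o(1)$ of uniform, on average over $w$. So up to an error with mean $o(1)$, the law $Q_a(w,\cdot)$ is a mixture of laws of the form
\[
Q^*=\E_S\,U(\,\cdot\mid E_S),
\]
where $E_S$ is the event that a fixed word of length $\ell'\le3\ell$ occupies $S$.

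Any specification of the colors in $j\le6\ell$ positions has $U$-probability $2^{-j}e^{O(A^2)}$. Hence, with $S'$ an independent copy of $S$,
\[
\sum_v\frac{Q^*(v)^2}{U(v)}=\E\frac{U(E_S\cap E_{S'})}{U(E_S)U(E_{S'})}
\le e^{CA^2}\,\E\,2^{|S\cap S'|}\le e^{CA^2}\Bigl(1+\frac{\ell'}n\Bigr)^{\ell'}\le e^{CA^2}.
\]
The Cauchy-Schwarz inequality gives
\[
\sum_v\min\{Q^*(v),U(v)\}\ge\Bigl(1+\sum_v\frac{Q^*(v)^2}{U(v)}\Bigr)^{-1}.
\]
So every $Q^*$, and every mixture of them, is within $1-2c_1$ of $U$, where $c_1>0$ depends only on $A$. Thus $\Delta_w(a)\le1-c_1$ for all but $o(1)$ of the choices of $w$. Some $w$ satisfies both bounds, and we may take $c_2=\log_2A$.
\end{proof}

\begin{remark}
Two questions remain open. We expect that the term $5\log_2\log n$ in Corollary~\ref{cor:main} is unnecessary for small $m$ too. It arises only because the boxes in Section~\ref{sec:cyc} must contain many cards. Also, we have not determined the mixing time from each individual order. In particular, we do not know whether some specially designed red-black order mixes in substantially fewer than $\frac12\log_2n$ shuffles.
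\end{remark}

\begin{thebibliography}{99}

\bibitem{Al} D. Aldous, Random walks on finite groups and rapidly mixing Markov chains, \emph{S\'eminaire de Probabilit\'es XVII}, Lecture Notes in Math. 986, Springer, 1983, 243--297.

\bibitem{ADS} S. Assaf, P. Diaconis and K. Soundararajan, A rule of thumb for riffle shuffling, \emph{Ann. Appl. Probab.} 21 (2011), 843--875.

\bibitem{BS} M. Bal\'azs and D. Z. Szab\'o, Comparing dealing methods with repeating cards, arXiv:1208.0695.

\bibitem{BD} D. Bayer and P. Diaconis, Trailing the dovetail shuffle to its lair, \emph{Ann. Appl. Probab.} 2 (1992), 294--313.

\bibitem{BMM} S. G. Bobkov, A. Marsiglietti and J. Melbourne, Concentration functions and entropy bounds for discrete log-concave distributions, \emph{Combin. Probab. Comput.} 31 (2022); arXiv:2007.11030.

\bibitem{CH} M. Conger and J. Howald, A better way to deal the cards, \emph{Amer. Math. Monthly} 117 (2010), 686--700.

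\bibitem{CV1} M. Conger and D. Viswanath, Riffle shuffles of decks with repeated cards, \emph{Ann. Probab.} 34 (2006), 804--819.

\bibitem{CV2} M. Conger and D. Viswanath, Shuffling cards for blackjack, bridge, and other card games, arXiv:math/0606031.

\bibitem{Di} P. Diaconis, \emph{Group Representations in Probability and Statistics}, Institute of Mathematical Statistics, 1988.

\bibitem{DF} P. Diaconis and J. Fulman, \emph{The Mathematics of Shuffling Cards}, American Mathematical Society, 2023.

\bibitem{Es} C.-G. Esseen, On the Kolmogorov-Rogozin inequality for the concentration function, \emph{Z. Wahrsch. Verw. Gebiete} 5 (1966), 210--216.

\bibitem{GO} P. W. Glynn and D. Ormoneit, Hoeffding's inequality for uniformly ergodic Markov chains, \emph{Statist. Probab. Lett.} 56 (2002), 143--146.

\bibitem{Ha} J. H{\aa}stad, The square lattice shuffle, \emph{Random Structures Algorithms} 29 (2006), 466--474.

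\bibitem{Ho} W. Hoeffding, Probability inequalities for sums of bounded random variables, \emph{J. Amer. Statist. Assoc.} 58 (1963), 13--30.

\bibitem{Mac} I. G. Macdonald, \emph{Symmetric Functions and Hall Polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem{Se} M. Sellke, Cutoff for the asymmetric riffle shuffle, \emph{Ann. Probab.} 50 (2022); arXiv:2103.05068.

\bibitem{SSW} M. Sellke, J. Shi and J. Wang, Universality of cutoff for riffle shuffling, arXiv:2510.22783.

\bibitem{Sh1} J. Shen, The $k$-cycle shuffling with repeated cards, arXiv:2603.27433.

\bibitem{Sh2} J. Shen, The cutoff profile for random transpositions on repeated cards in the full range of parameters, arXiv:2604.23890.

\end{thebibliography}

\end{document}
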